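# Global regularity and scattering for the skew mean curvature flow with small critical Sobolev norm in all dimensions n ≥ 2

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The skew mean curvature flow for immersions $F(t):\mathbb R^n\to\mathbb R^{n+2}$ is
$$(\partial_tF)^\perp=JH.\tag{1}$$
Here $H$ is the mean curvature vector, and $J$ is the positive rotation by $\pi/2$ in the normal plane, extended by zero on the tangent space. Write $F_j=\partial_jF$, $X=\partial F$, $g=I+h$ for the induced metric, $N$ for the normal projection, and $A$ for the second fundamental form. Let $E(x)=(x,0,0)$, and let $\mathcal E$ be the set of immersions in $E+H^\infty$. The scale-invariant Sobolev norm is
$$\|F\|_*=\|\partial^2F\|_{\dot H^{n/2-1}}.$$

### Previous results

- Li [L2] proved global regularity, scattering and existence of wave operators for $n\ge3$ and $F_0-E$ small in $H^k$, $k\ge n+4$. He remarked that the critical index $n/2+1$ seems to need new ideas. His earlier result [L1] also requires smallness in $W^{2,q}$ with $q<2$.
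- Huang, Li and Tataru [HLT] lowered the regularity for $n\ge4$, remaining above scaling.
- The best result I know is global well-posedness for curvature small in the critical Besov space $\dot B^{n/2-1}_{2,1}$. It is due to Lai, Shao, Zhang and Zhou [LSZZ] for $n\ge5$, and to Shao, Zhang and Zhou [SZZ] for $n\ge3$.
- Ifrim and Tataru [IT] treat cubic equations $iu_t+g^{jk}(u,\partial u)\partial_{jk}u=\mathcal N(u,\partial u)$ for $n\ge2$, more than half a derivative above scaling. The graph form of (1) contains $\partial^2\bar u$, so it is not of this form.

### New results

**Theorem 1.** Let $n\ge2$, $\Lambda\ge2$, and let $s\ge n+14$ be an integer. There is $\epsilon_0(n,\Lambda,s)>0$ such that the following holds. In (a) and (b), let $F_0\in\mathcal E$ satisfy
$$\Lambda^{-1}I\le g_0\le\Lambda I,\qquad \|F_0\|_*\le\epsilon_0.\tag{2}$$

**(a)** The smooth solution of (1) is global. After a time-dependent reparametrization,
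$$\sup_t\|F(t)\|_*\lesssim\|F_0\|_*,\qquad |g-I|\lesssim\|F_0\|_*^2,\qquad \sup_t\|F(t)-E\|_{\dot H^s}<\infty .$$

**(b)** For large $|t|$ the submanifold is the graph of a function $u(t):\mathbb R^n\to\mathbb C$. There are $u_\pm\in H^s$ with $\|u(t)-e^{it\Delta}u_\pm\|_{H^{s-1}}\to0$ as $t\to\pm\infty$.

**(c)** Every $u_+\in H^\infty$ with $\|u_+\|_{\dot H^{n/2+1}}\le\epsilon_0$ is the asymptotic state, in this sense, of a global strong solution with $\partial^2F\in L^\infty_t\dot H^{s-2}$.

A *strong solution* is a continuous $F$ such that $g$ is uniformly comparable to $I$, $\partial^2F$ and $F_t$ lie in $L^\infty_tL^n_x$, and (1) holds almost everywhere.

**Theorem 2.** For $n=2$, every $F_0\in\mathcal E$ with $\int|A|^2d\mu$ sufficiently small has a global smooth evolution, which scatters as in (b).

**Corollary 3.** After decreasing $\epsilon_0$, every $F_0\in E+H^{n/2+1}$ satisfying (2) is, up to a bi-Lipschitz reparametrization, the initial value of a global strong solution.

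These results go beyond [SZZ] in two ways. First, they include $n=2$, where I know of no earlier global result under $L^2$-based smallness alone. Second, the critical Sobolev norm replaces the Besov norm.

Besov smallness forces the tangent planes to be nearly horizontal, whereas (2) does not. For example, rotate $E(x)$ in the $(x_1,x_{n+1})$-plane by the angle $\pi\chi(\ell^{-1}\log|x|)$, where $\chi$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Then $\|F_0\|_*=O(\ell^{-1/2})$ and $g_0=I+O(\ell^{-1})$, but the submanifold is not a graph.

Unlike [SZZ], I do not prove uniqueness or continuous dependence for rough data.

### Method and credits

We use Tao's frequency envelopes and a version of his caloric frame [T1, T2]; see also [BIKT]. Interaction Morawetz estimates come from [CKSTT, CGT, PV]. Their use in a quasilinear bootstrap, and the cancellation for real cubic symbols, are ideas of [IT]. They were applied to (1) in [LSZZ, SZZ].

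The main additional ingredient is the paraproduct coordinate condition (4). It makes the metric and the tangential velocity exactly bilinear, with no singular operator acting on high–high interactions.

We quote the following local theory.

**Local theory** [L2, Theorem 7.1]. For $n\ge2$, each $F_0\in\mathcal E$ generates a unique local smooth solution of $F_t=JH$, continuous with values in $\mathcal E$. If its maximal time is finite, then $\|A(t)\|_{L^\infty}$ is unbounded.

By reflection it suffices to treat $t\ge0$.

## 2. Coordinates

The letters $\lambda,\mu,\nu,\sigma$ denote dyadic numbers. The operator $P_{\le\tau}$ has a real radial symbol, equal to $1$ for $|\xi|\le\tau$ and to $0$ for $|\xi|\ge2\tau$. Put $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. Thus $P_{\le\tau}E=E$ and $P_\lambda E=0$. The letter $\kappa$ denotes various smooth functions, cut off outside a neighbourhood of the relevant compact set.

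Poincaré's inequality gives
$$\operatorname{dist}\big(P_{\le\tau}X(x),X(\mathbb R^n)\big)\lesssim\|\partial X\|_{L^n_x}\lesssim\|F\|_* .\tag{3}$$

Fix a dyadic $K\ge128$, chosen in Section 6 and depending only on $n$. Put $S_\nu=P_{\le\nu/K}$ and $\tilde P_\nu=\sum_{\nu/K<\mu<K\nu}P_\mu$. Call $F\in\mathcal E$ *gauged* if
$$\mathcal G_j(F):=\sum_\nu S_\nu F_j\cdot P_\nu F=0,\qquad 1\le j\le n.\tag{4}$$
Apply Bony's decomposition to $F_j\cdot F_k$ and subtract $\partial_k\mathcal G_j+\partial_j\mathcal G_k$. For gauged $F$ this gives
$$h=\sum_\nu h^\nu,\qquad h^\nu_{jk}=\tfrac12\big(\tilde P_\nu F_j\cdot P_\nu F_k+\tilde P_\nu F_k\cdot P_\nu F_j\big)-2S_\nu F_{jk}\cdot P_\nu F.\tag{5}$$
Similarly, the derivative of $\mathcal G_j$ in the direction $Y$ is $Y\cdot F_j-\mathcal V_jY$, where
$$\mathcal V=\sum_\nu\mathcal V^\nu,\qquad \mathcal V^\nu_jY=P_{\le K\nu/2}Y\cdot P_\nu F_j-S_\nu\partial_jY\cdot P_\nu F .$$

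For $1<p<\infty$ we have
$$\begin{gathered}\|h\|_{L^\infty_x\cap\dot H^{n/2}}\lesssim\sum_\nu\nu^{n/2}\|h^\nu\|_{L^2_x}\lesssim\|F\|_*^2,\\ \|\partial h\|_{L^p_x}\lesssim\|F\|_*\|\partial X\|_{L^p_x},\qquad \|\mathcal VY\|_{L^p_x}\lesssim\|F\|_*\|Y\|_{L^p_x}.\end{gathered}\tag{6}$$
Indeed, with $a_\nu=\nu^{n/2}\|P_\nu X\|_{L^2_x}$, the $\nu$-th summand in the first line is $\lesssim a_\nu\sum_{\mu<K\nu}(\mu/\nu)a_\mu$. The second line follows from the square function and maximal inequalities, because $\sum_\nu\|P_\nu X\|_{L^\infty_x}^2\lesssim\|F\|_*^2$.

Fix a small $\epsilon_1>0$. Along a path of gauged immersions with $\|F\|_*\le\epsilon_1$, differentiating (4) yields
$$F_\tau\cdot F_j=\mathcal V_jF_\tau,\qquad \|F_\tau\|_{L^p_x}\lesssim\|NF_\tau\|_{L^p_x}\quad(p=2,n).\tag{7}$$

**Lemma 4.** Let $\tilde F(\tau)$, $\tau\in[0,1]$, be a $C^1$ path in $\mathcal E$, with $\tilde F(0)$ gauged and $\|\tilde F(0)\|_*<\epsilon_1$. There is a $C^1$ path of diffeomorphisms $\Phi(\tau)\in\mathrm{id}+H^\infty$, starting at the identity, such that $F=\tilde F\circ\Phi$ is gauged. It exists up to $\tau=1$, or until $\|F\|_*$ reaches $\epsilon_1$.

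*Proof.* The linearization of (4) under reparametrizations is $Z\mapsto gZ-\mathcal V(Z^kF_k)$. By (6) it is invertible on $L^2$. Since $\mathcal V$ maps $L^2$ into $H^\infty$, it is invertible on every $H^k$. So the implicit function theorem applies in $H^k$ for all large $k$, and only a priori bounds are needed.

By (6), $\Phi$ is uniformly bi-Lipschitz. With $\tilde X^+=\tilde g^{-1}\tilde X^T$,
$$\partial\Phi=(\tilde X^+\circ\Phi)X,\qquad N=\tilde N\circ\Phi,\qquad \partial X=-(\partial N)X+\kappa(X)\partial h.\tag{8}$$
By (7), $F_\tau$ and $F-E$ are bounded in $L^2$. By (6) and (8), $\partial X$ is bounded in $L^2\cap L^{4n}$, so $X$ is bounded in $C^{3/4}$.

Suppose $X$ is bounded in the Hölder–Zygmund class $C^r$, $r\ge3/4$. Then $h$ is bounded in $C^{r+3/4}$ by (5). By (8), $N$ is bounded in $C^{r+1}$ and $X$ in $C^{r+3/4}$. Hence all derivatives of $X$ are bounded.

Now (5) gives $\|h\|_{H^{k}}\le C_k\|F-E\|_{H^{k}}$ for $k\ge1$. By induction, (8) bounds $F-E$, and hence $\Phi-\mathrm{id}$, in every $H^k$. ∎

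**Lemma 5.** If $F_0\in\mathcal E$ satisfies (2), it has a gauged reparametrization $F$ with $\|F\|_*\lesssim\|F_0\|_*$.

*Proof.* Join $E$ to $P_{\le\tau_0}F_0$ by a segment, with $\tau_0$ very small, and continue along $P_{\le\tau}F_0$, $\tau_0\le\tau\le\infty$. This path $\tilde F$ is piecewise $C^1$ when the second part is parametrized by $-1/\tau$. Its metrics are uniformly nondegenerate by (3), and $\|\tilde F\|_*\lesssim\|F_0\|_*$.

Apply Lemma 4 under the bootstrap assumptions $\|F\|_*\le\epsilon_1$ and $\|\partial\Phi\|_{\dot H^{n/2}}\le1$. Recall that $L^\infty\cap\dot H^{n/2}$ is an algebra that multiplies $\dot H^r$ for $0\le r<n/2$. Hence composition with $\Phi$ is bounded on $\dot H^r$ for $0\le r\le n/2$: interpolate for $r\le1$, then use the chain rule. Thus (6) and (8) give
$$\|F\|_*\lesssim\|F_0\|_*+\|F\|_*^2,\qquad \|\partial\Phi\|_{\dot H^{n/2}}\lesssim\|F_0\|_*+\|F\|_* .$$
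This closes the bootstrap. ∎

## 3. The bootstrap

Let $F$ be a gauged solution on $[0,T]$ with $\|F\|_*<\epsilon_1$ and $F(0)\ne E$. From now on $\|\cdot\|_p$ is the space-time norm. By (7),
$$F_t=Jg^{jk}F_{jk}+g^{jk}V_jF_k,\qquad V=\sum_\nu V^\nu,\quad V^\nu=\mathcal V^\nu F_t,\qquad \|F_t\|_{L^n_x}\lesssim\|F\|_*.\tag{9}$$
Define the envelope
$$c_\lambda=C_0\sum_\mu\min\{(\lambda/\mu)^{1/4},(\mu/\lambda)^s\}\,\mu^{n/2}\|P_\mu X(0)\|_{L^2_x},\qquad \epsilon=\|c\|_{\ell^2}\approx C_0\|F(0)\|_* .$$
For $\nu\ge\lambda$ it satisfies $(\lambda/\nu)^s\le c_\nu/c_\lambda\le(\nu/\lambda)^{1/4}$.

Put $M=2s$, fix a dyadic $\eta_1\le K^{-6}/(M+2)$, and put $\eta=K^{-3}\eta_1$. Implicit constants may depend on these numbers, but not on $C_0,\epsilon,T$. Both (1) and (4) are invariant under dyadic parabolic scaling, so we state most estimates at frequency one.

### The localized unknown

By (3) and (6), $X^\tau=P_{\le\tau}X$ has nearly orthonormal columns. Let $N^\tau$ be its normal projection, and solve
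$$\partial_\tau m^\tau=(\partial_\tau N^\tau)m^\tau,\qquad m^{0}=(0,\dots,0,1,i).$$
The coefficient is integrable at $\tau=0$ by Bernstein's inequality. The equation is parallel transport, so $\operatorname{Re}m^\tau,\operatorname{Im}m^\tau$ form a positive orthonormal frame normal to $X^\tau$.

Let $Q$ be either $P_1$ or the *wide* multiplier $\sum_{K^{-4}\le\mu\le K^4}P_\mu$. Set
$$X^\circ=X^\eta,\quad m=m^\eta,\quad W=QF,\quad w=m\cdot W,\quad (\gamma_{jk})=I+\sum_{\nu\le\eta}h^\nu .$$
Dot products are complex bilinear, and $(\gamma^{jk})$ is the inverse matrix. The symbols $J^\circ$, $g_\circ$ and $\top$ (tangential part) refer to $X^\circ$. Note that $m\cdot J^\circ Y=i\,m\cdot Y$.

Define
$$[U,U']_\mu^2=\sup_z\int_0^T\!\!\iint\langle\mu(x-y-z)\rangle^{-3}|U(t,x)|^2|U'(t,y)|^2\,dx\,dy\,dt,$$
$$\mathcal D(w)=\iint\frac{|(\partial_x-\partial_y)(w(x)w(y))|^2}{\langle x-y\rangle^3}+\iint\mathsf k(x-y)|w(x)|^2|w(y)|^2,$$
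where
$$\mathsf k=-\Delta^2\langle x\rangle=(n-1)(n-3)\langle x\rangle^{-3}+6(n-3)\langle x\rangle^{-5}+15\langle x\rangle^{-7}.$$
For $n=2$ one has $\hat{\mathsf k}=2\pi(|\xi|+|\xi|^2)e^{-|\xi|}$. So both terms of $\mathcal D$ are nonnegative for every $n\ge2$.

The bootstrap assumptions are:

- **(B1)** $\|P_\lambda X\|_{L^\infty L^2}\le\lambda^{-n/2}c_\lambda$.
- **(B2)** $[P_\lambda X,P_\mu X]_\mu\le(\lambda\mu)^{-(n+1)/2}c_\lambda c_\mu$ for $\mu\le\lambda/K$.
- **(B3)** For $n\ge3$, $\|P_\lambda X\|_4\le\lambda^{-(n+2)/4}c_\lambda$. For $n=2$, $\|P_\lambda X\|_{L^4L^{8,4}}\le\lambda^{-3/4}c_\lambda$, where $L^{8,4}$ is the Lorentz space.
- **(B4)** For $n=2$ and wide $Q$, $\int_0^T\mathcal D(w)\,dt\le c_1^4$, together with all dyadic rescalings of this bound.

**Proposition 6.** If $C_0$ is large and then $\epsilon$ is small, (B1)–(B4) imply the same bounds with a factor $1/2$.

We assume (B1)–(B4) until the end of Section 6.

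### First consequences

Let $\omega_\nu(y)=\nu^n\langle\nu y\rangle^{-n-3}$ and
$$\phi_\nu=\omega_\nu*|P_\nu X|,\qquad e_\nu=\nu^{-1}\omega_\nu*|P_{\le K\nu}(\partial X,F_t)| .$$
Translation by $y$ changes these functions by a factor $\lesssim\langle\nu y\rangle^{n+3}$. We have $\phi_\nu\lesssim e_\nu\lesssim\epsilon$ and
$$|h^\nu|+\nu^{-1}|V^\nu|\lesssim e_\nu\phi_\nu,\qquad|\partial_th^\nu|\lesssim\nu^2e_\nu^2.\tag{10}$$
Each further spatial derivative costs a factor $\nu$.

Bernstein's inequality and interpolation give
$$\|\phi_\mu\phi_\lambda\|_2\lesssim\mu^{-1/2}\lambda^{-(n+1)/2}c_\mu c_\lambda,\qquad \|\phi_\lambda\|_p\lesssim\lambda^{-(n+2)/p}c_\lambda\quad(5\le p\le\infty).\tag{11}$$
The first bound holds for all $\mu,\lambda$, except when $n=2$ and $K^{-1}<\mu/\lambda<K$. For $n=2$ we also have $\|\phi_\lambda\|_{L^6L^4}\lesssim\lambda^{-5/6}c_\lambda$.

The product bounds in (11) and in the next lemma are **uniform under spatial translations of either factor**.

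**Lemma 7.** If $n\ge3$, or if $n=2$ and $\nu\le K^{-3}\lambda$, then
$$\|e_\nu\phi_\lambda\|_2\lesssim\epsilon_{\nu\lambda}\,\nu^{-1/2}\lambda^{-(n+1)/2}c_\lambda,\qquad\text{where }\sum_\nu\epsilon_{\nu\lambda}^2\le\epsilon^2 .$$
If $n=2$, then $e_\nu$ obeys the same bounds as $\phi_\nu$ in $L^5_{t,x}$, $L^6_{t,x}$ and $L^6L^4$, with $\epsilon$ in place of $c_\nu$.

*Proof.* By (9), $F_t=\sum_\sigma(\kappa(X)\partial P_\sigma X+\kappa(X)V^\sigma)$. Apply $P_{\le K\nu}$. For $\sigma\ge16K\nu$, only the part $\kappa_\sigma$ of $\kappa(X)$ at frequencies comparable to $\sigma$ contributes to the first product. Put $y_\sigma=\sigma(e_\sigma+|\kappa_\sigma|)$, so that $\|y_\sigma\|_{L^\infty L^n}\lesssim\epsilon$. Then
$$e_\nu\lesssim\sum_{\sigma<16K\nu}\frac\sigma\nu\,\omega_\nu*\phi_\sigma+\sum_{\sigma\ge16K\nu}\nu^{-1}\omega_\nu*(y_\sigma\phi_\sigma).$$
By Hölder's inequality each term of the second sum is $\lesssim(\omega_\nu*\phi_\sigma^2)^{1/2}$.

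Summing proves the last assertion, since the exponents $\frac45,\frac23,\frac56$ lie in $(0,1)$. By (11) it also proves the first, with $\epsilon_{\nu\lambda}\approx\sum_\sigma\min(\sigma/\nu,\nu/\sigma)^{1/2}c_\sigma$, apart from the terms $K^{-1}<\sigma/\lambda<K$ when $n=2$.

For those terms, the bound $|\kappa_\sigma(x)|\lesssim\int\omega_\sigma(y)|X(x-y)-X(x)|\,dy$ gives $\|y_\sigma\|_{L^6L^4}\lesssim\epsilon\sigma^{1/6}$. The embedding $\dot H^{1/2}\subset L^4$ and Plancherel's theorem give $\sum_\nu\nu^{-1}\|\omega_\nu*\rho\|_{L^4_x}^2\lesssim\|\rho\|_{L^2_x}^2$. Hence
$$\sum_\nu\nu^{-1}\!\int\|\omega_\nu*(y_\sigma\phi_\sigma)\|_{L^4_x}^2\|\phi_\lambda\|_{L^4_x}^2dt\lesssim\|y_\sigma\|_{L^6L^4}^2\|\phi_\sigma\|_{L^6L^4}^2\|\phi_\lambda\|_{L^6L^4}^2\lesssim\epsilon^4\lambda^{-3}c_\lambda^2 ,$$
which is the required square-summable bound. ∎

Put
$$\phi=\sum_{K^{-5}\le\mu\le K^5}\phi_\mu,\qquad\zeta=\sum_{\nu\le\eta}\nu e_\nu,\qquad\Theta=\sum_{\nu\le\eta}\nu e_\nu^2 .$$
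Lemma 7 and (10) give
$$\|\zeta\phi\|_2^2+\|\Theta\phi^2\|_1\lesssim\epsilon^2c_1^2,\tag{12}$$
$$|\partial_{t,x}\gamma|+|\partial^2\gamma|+|\partial^3\gamma|\lesssim\Theta,\qquad|\gamma(x)-\gamma(y)|\lesssim|x-y|\big(\Theta(x)+\Theta(y)\big).\tag{13}$$

For a space or time derivative $\partial_\alpha$, write $\partial_\alpha m^\tau=(\partial_\alpha N^\tau)m^\tau+iB^\tau_\alpha m^\tau$. The transport equation gives
$$\partial_\tau B^\tau_\alpha=\operatorname{Im}\big((\partial_\tau N^\tau)\bar m^\tau\cdot(\partial_\alpha N^\tau)m^\tau\big).$$
For $\nu/2\le\tau\le\nu\le\eta$, this expression and its spatial gradient are $O(e_\nu^2)$. So $|B^\eta|+|\partial B^\eta|\lesssim\Theta$. Consequently
$$\partial X^\circ,\ \partial_{t,x}m,\ \partial^2m=O(\zeta),\qquad N^\eta\partial_{t,x}m,\ N^\eta\partial^2m=O(\Theta).\tag{14}$$
In particular $|w|+|\partial w|\lesssim\phi$.

**Lemma 8.** There is a function $r$ with $r\lesssim\epsilon\phi$ and $\|r\|_2\lesssim\epsilon c_1$ such that
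$$|W^\top|+|(\partial W)^\top|+\big||w|-|W|\big|+\big||\partial w|-|\partial W|\big|\lesssim r .$$
Moreover, for $\psi\in C_c^\infty$,
$$\psi(D)W=\tfrac12\big(\bar m\,\psi(D)w+m\,\psi(D)\bar w\big)+O(r).\tag{15}$$

*Proof.* Let $q$ be the kernel of $Q$. Applying $Q$ to (4) gives
$$X^\circ_j(x)\cdot W(x)=\sum_{K^{-5}\le\nu\le K^5}\int q(y)\big(X_j^\circ(x)-S_\nu F_j(x-y)\big)\cdot P_\nu F(x-y)\,dy .$$
The same identity holds for $\partial W$, with $\partial q$ in place of $q$. So we may take
$$r=\zeta\phi+\sum_{K^{-5}\le\nu\le K^5}\ \sum_{\mu\le\nu/K}\mu\,\phi_\mu\phi_\nu ,$$
which is estimated by (11) and (12). For (15), write $W=\frac12(\bar mw+m\bar w)+W^\top$ and commute $\psi(D)$ with $m$ using (14). ∎

## 4. Products in two dimensions

In this section $n=2$. We will use the following fact:
$$\text{multiplication by }\chi\text{ has norm}\lesssim\|\chi\|_{L^\infty}+\|\partial\chi\|_{L^{2,\infty}}\text{ on }\dot H^{1/2}(\mathbb R^2).\tag{16}$$
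The bound is clear on $L^3$. It holds on $\dot W^{1,3/2}$ by the Lorentz–Sobolev embedding. Interpolation gives (16).

**Lemma 9.** Let $\psi_1,\psi_2\in C_c^\infty$ and $b=\psi_1(D)w(\cdot+y_1)\,\overline{\psi_2(D)w(\cdot+y_2)}$. Then
$$\|b\|_{\dot H^{1/2}}\lesssim\langle y_1\rangle^4\langle y_2\rangle^4\,\mathcal D(w)^{1/2}.$$

*Proof.* Let $k$ be the convolution of a Gaussian with $\langle z\rangle^{-8}$, so $k\approx\langle z\rangle^{-8}$. Regard $w_x=w(x-\cdot)$ as an element of $L^2(k\,dz)$, and put $\rho(x)=\|w_x\|^2=k*|w|^2(x)$. Expanding both sides shows
$$\|w_x\otimes\bar w_x-w_y\otimes\bar w_y\|^2=|\rho(x)-\rho(y)|^2+\|w_x\otimes w_y-w_y\otimes w_x\|^2 .$$
Integrate against $\langle x-y\rangle^{-3}dx\,dy$. The first term on the right contributes $\lesssim\|\rho\|_{\dot H^{1/2}}^2\lesssim\mathcal D(w)$.

For the second, $w(x-z)w(y-z')-w(x-z')w(y-z)$ is the integral of $(z'-z)\cdot(\partial_x-\partial_y)(w\otimes w)$ along a segment. So this term contributes
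$$\lesssim\mathcal D(w)\iint\langle z-z'\rangle^5k(z)k(z')\,dz\,dz'\lesssim\mathcal D(w).$$

By Cauchy–Schwarz, $|b(x)-b(y)|\lesssim\langle y_1\rangle^4\langle y_2\rangle^4\|w_x\otimes\bar w_x-w_y\otimes\bar w_y\|$. Since $b$ has bounded spectrum, $\iint\langle x-y\rangle^{-3}|b(x)-b(y)|^2\approx\|b\|_{\dot H^{1/2}}^2$. ∎

**Lemma 10.** Let $\psi_1,\psi_2\in C_c^\infty$ be supported in $K^{-4}\le|\xi|\le K^4$, with $\operatorname{supp}\psi_1$ disjoint from $\pm\operatorname{supp}\psi_2$. Then
$$\big\|\,|\psi_1(D)F(\cdot+y)|\,|\psi_2(D)F|\,\big\|_2\lesssim\langle y\rangle^4c_1^2 .$$

*Proof.* Use (15) with wide $Q$. The errors contribute $\lesssim\|r\|_2\|\phi\|_\infty\lesssim c_1^2$. Each main term is bounded by $|b|$, where $b$ is as in Lemma 9 and has spectrum away from the origin. Apply (B4). ∎

## 5. The source term

Define
$$f=iw_t+\partial_j(\gamma^{jk}\partial_kw).$$
Let $\mathcal X$ be the set of real functions $\chi$ with $|\chi|\le1$ and $|\partial\chi|\le\langle x-x_0\rangle^{-1}$ for some $x_0$.

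**Proposition 11.** For each $j$,
$$\int_0^T\sup_{\chi\in\mathcal X}\Big(\Big|\operatorname{Im}\!\int\chi\bar wf\,dx\Big|+\Big|\operatorname{Re}\!\int\big(2\chi\gamma^{jk}\partial_k\bar w+\partial_k(\chi\gamma^{jk})\bar w\big)f\,dx\Big|\Big)dt\lesssim\epsilon c_1^2 .$$

*Proof.* Call a part $f'$ of $f$ *negligible* if $\|\phi f'\|_1\lesssim\epsilon c_1^2$. Such parts satisfy the estimate.

**Step 1: the equation.** Fix $(t,x)$, and freeze $m,X^\circ,\gamma$ at that point. As functions of $x'=x-y$, put
$$u=m\cdot F(x'),\qquad\delta X=X(x')-X^\circ,\qquad\delta g=g(x')-\gamma .$$
By (14) and Lemma 8,
$$f(x)=\int q(y)R(x-y)\,dy+O(\Theta\phi+\zeta r),\qquad R=i\,m\cdot F_t+\gamma^{jk}u_{jk}.$$
The error is negligible by (12). Write $H=g^{jk}F_{jk}-\Gamma^kF_k$, where $\Gamma=\kappa(X)\partial h$. Then (9) gives
$$R=(\gamma^{jk}-g^{jk})u_{jk}+(\Gamma^k+ig^{jk}V_j)u_k+i\,m\cdot(J-J^\circ)H.\tag{17}$$

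We have $u_k=m\cdot\delta X_k$. Also, $m\cdot(J-J^\circ)N$ vanishes to second order at $\delta X=0$, because the normal–normal block of a variation of $J$ is zero. Thus $R$ is a sum of terms
$$\kappa(m,X^\circ,\gamma,X(x'))\,\mathcal M,\qquad\mathcal M\in\{\delta g\,\partial X,\ \ \partial h\,\delta X,\ \ V\delta X,\ \ \delta X\,\delta X\,\partial X\}.$$

**Step 2: Taylor expansion.** Decompose
$$\delta X=\sum_\mu\big(P_\mu X(x')-1_{\mu\le\eta}P_\mu X(x)\big),\qquad\delta g=\sum_\nu\big(h^\nu(x')-1_{\nu\le\eta}h^\nu(x)\big).$$
Up to a power of $\langle y\rangle$, the pieces are bounded by $\min(1,\mu)\phi_\mu(x')$ and $\min(1,\nu)e_\nu\phi_\nu(x')$. We suppress powers of $\langle y\rangle$, since $q$ is Schwartz.

Expand $\kappa$ in its last argument around $X^\circ$, with remainder $O(|\delta X|^M)$. By (11) and $c_\mu\le\epsilon^{1-1/M}c_\mu^{1/M}$,
$$\||\delta X|^M\|_2\lesssim\epsilon c_1,\qquad\||\delta X|^M\|_{5/3}\lesssim\epsilon .$$
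Moreover $|\mathcal M|\lesssim\sum_\nu\nu\phi_\nu$. For $\nu\notin[K^{-6},K^6]$, combine the first bound with $\sum\nu\|\phi\phi_\nu\|_2\lesssim\epsilon c_1$. For the other $\nu$, combine the second with $\|\phi\|_5\|\phi_\nu\|_5\lesssim c_1^2$. So the remainder is negligible.

**Step 3: polynomial terms.** Decompose all factors of $\mathcal M(\delta X)^k$, $0\le k<M$, dyadically. Let $L$ be the largest index in a resulting product. A piece of index $\mu$ has $x'$-spectrum in $|\xi|\le2K\mu$, so $Q$ annihilates the product unless $L\ge\eta_1$. In that case the product is bounded by
$$L\prod_i\min(1,\mu_i)\phi_{\mu_i}\cdot\big[\min(1,\nu)\,e_\nu\phi_\nu\big],\tag{18}$$
where the bracket may be absent. Counting $e_\nu$ and $\phi_\nu$ separately, there are at least three factors.

Factors not mentioned below are placed in $L^\infty$. Summing over their indices costs a power of $\log(2+L)$. This is harmless because
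$$\sum_{L\ge\eta_1}L\cdot L^{-(n+1)/2}c_L\log^C(2+L)\lesssim c_1 .$$

(i) *The bracket is present and $\nu\le\eta$.* Then $L$ is one of the $\mu_i$, and
$$\sum_{\nu\le\eta}\nu\|e_\nu\phi_L\|_2\|\phi_\nu\phi\|_2\lesssim L^{-(n+1)/2}c_Lc_1\sum_\nu\epsilon_{\nu L}c_\nu\lesssim\epsilon^2L^{-(n+1)/2}c_Lc_1 .$$
These terms are negligible. From now on $\nu>\eta$.

(ii) *$n\ge3$.* Pair $\phi_L$ with another factor, choosing $e_\nu$ if it is present. Pair $\phi$ with a third factor. Apply (11) and Lemma 7 to the two pairs. Since $\sum_\mu\min(1,\mu)\mu^{-1/2}<\infty$, these terms are negligible. **This proves the proposition for $n\ge3$.**

(iii) *$n=2$, with at least four factors.* If $L\le K^6$, put $\phi$, $\phi_L$ and three other factors in $L^5$. Otherwise put $\phi\phi_L$ in $L^2$ and three other factors in $L^6$. These terms are negligible.

**Step 4: reduction to quartic forms for $n=2$.** In the remaining terms containing $V^\nu=\mathcal V^\nu F_t$, substitute
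$$F_t=J^\circ g_\circ^{jk}F_{jk}+O\big(|\delta X||\partial X|+|V|\big).$$
The error produces averages of products of the form (18), with four translated factors and $L\ge\eta_1$. They are negligible by (i) and (iii).

After decomposing each factor dyadically, what remains of $f$ is a sum of terms $\kappa(x)\int q(y)\Phi_1\Phi_2\Phi_3\,dy$. Here $|\partial\kappa|\lesssim\zeta$, and $\Phi_i$ is a component of $\partial^{\alpha_i}P_{\mu_i}F(x-y)$. If $\Phi_i$ comes from $\delta X$ and $\mu_i\le\eta$, its value at $x$ is subtracted. We have
$$\sum_i|\alpha_i|=4,\qquad|\Phi_1\Phi_2\Phi_3|\lesssim L\prod_{i=1}^3\min(1,\mu_i)\phi_{\mu_i},\qquad L=\max_i\mu_i\ge\eta_1 .$$

Uniformly under translations of the factors,
$$\sum_{\mu_1,\mu_2,\mu_3}\int_0^T\sup_{x_0}\int\big(\zeta+\langle x-x_0\rangle^{-1}\big)\,\phi\,L\prod_{i=1}^3\min(1,\mu_i)\phi_{\mu_i}\,dx\,dt\lesssim\epsilon c_1^2.\tag{19}$$
For $\zeta\in L^5\cap L^6$ this is the estimate in (iii). For the other weight and $L\le K^6$, use $\langle x\rangle^{-1}\in L^{2,\infty}$ and four $L^4L^{8,4}$ bounds. For $L>K^6$, use $\langle x\rangle^{-1}\in L^4$, $\phi\phi_L\in L^2$, and two $L^4L^8$ bounds.

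Estimate (19) handles all terms of the proposition in which a derivative falls on $\chi$, $\gamma$ or $m$. After writing $W=\sum P_{\mu_0}W$, we are left with integrals
$$\int\chi\kappa\,\Phi_0\Phi_1\Phi_2\Phi_3\,dx ,$$
where $\Phi_0$ is a component of $P_{\mu_0}W(x)$ or $\partial P_{\mu_0}W(x)$, and $\mu_0\approx1$.

Call such a term *oscillatory* if the product of the four factors has spectrum in $|\xi|\gtrsim1$. The product is then the divergence of its convolution with an integrable kernel. Integration by parts and (19) therefore control all oscillatory terms.

**Step 5: unbalanced terms.** Order the four indices as $L_1\ge L_2\ge L_3\ge L_4$, and note that $L_2\gtrsim1$. Suppose $L_1\ge K^3L_4$. There are three cases.

- If $L_3\le L_2/K$, apply (11) to the pairs $(L_1,L_3)$ and $(L_2,L_4)$, and sum as in (ii).
- If $L_2\le L_1/K$, the term is oscillatory.
- Otherwise $L_1\approx L_3$ and $L_4\le L_3/K$.

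In the third case, split the three highest factors smoothly into boundedly many pieces whose spectra have diameter at most $L_3/100$. Choose points $\xi_1,\xi_2,\xi_3$ in these spectra.

If each of $\xi_2,\xi_3$ is within $L_3/10$ of $\xi_1$ or of $-\xi_1$, then $|\xi_1+\xi_2+\xi_3|\ge3L_3/10$. The term is then oscillatory.

If not, Lemma 10 at scale $L_3$ applies to two of the three pieces. A relative translation by $y$ between them occurs only if $L_3\approx1$. Apply (11) to the third piece and the lowest factor. The resulting bound is
$$L_1\min(1,L_4)\cdot L_1^{-2}c_{L_1}^2\cdot\epsilon^2L_1^{-3/2}L_4^{-1/2},$$
and its sum is $\lesssim\epsilon^2c_1^2$.

**Step 6: balanced terms.** Boundedly many index choices satisfy $L_1<K^3L_4$, and all their indices exceed $\eta$. Let $v$ be the localized unknown at scale $\mu_0$, with the wide multiplier. Using (15), replace each $\partial^{\alpha_i}P_{\mu_i}F(x')$ by
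$$\operatorname{Re}\big(\bar m(x)U_i(x')\big),\qquad U_i=\partial^{\alpha_i}P_{\mu_i}v ,$$
and treat $\Phi_0$ in the same way.

The errors from (15) are estimated in $L^2$, with the other three factors in $L^6$. The frame at scale $\mu_0$ and position $x'$ differs from $m(x)$ by $O(\sum_{\nu\le K^5\eta}\nu e_\nu)$. That error is estimated by five $L^5$ bounds.

Now inspect (17). The terms containing $h$ become real multiples of $\operatorname{Re}(U_1\bar U_2)U_3$. The terms containing $V$ become real multiples of
$$i\operatorname{Re}(iU_1\bar U_2)U_3=\tfrac12(\bar U_1U_2-U_1\bar U_2)U_3 .$$

For the last term of (17), take $\delta X$ normal to $X^\circ$. Parametrize the normal plane of $X$ by its projection $z$ to the normal plane of $X^\circ$. Its metric is $I+\mathsf B$, where $\mathsf Bz=g_\circ^{jk}(\delta X_j\cdot z)\delta X_k$. Its rotation is therefore
$$J^\circ(I+\mathsf B)\det(I+\mathsf B)^{-1/2}=J^\circ\big(I+\mathsf B-\tfrac12\operatorname{tr}\mathsf B\big)+O(|\delta X|^4).$$
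So the cubic part of that term is $-\frac12g_\circ^{jk}g_\circ^{ab}u_ju_k\bar u_{ab}$.

Thus, after relabelling, every balanced contribution to $f$ is $\kappa\,Q(U_1\bar U_2U_3)$, where $\kappa=\kappa(X^\circ,\gamma)$ is **real** and there are four derivatives in total. Both integrals in the proposition become sums of terms
$$\int\chi\kappa\operatorname{Im}T_p(v,\bar v,v,\bar v)\,dx ,$$
where $T_p$ is the quadrilinear Fourier multiplier with a real symbol $p\in C_c^\infty(\mathbb R^8)$. Here $\xi_1,\dots,\xi_4$ denote the frequencies of the four copies of $v$. The symbol of $\operatorname{Im}T_p$ is
$$\tfrac1{2i}\big(p(\xi_1,\xi_2,\xi_3,\xi_4)-p(\xi_2,\xi_1,\xi_4,\xi_3)\big)=(\xi_1-\xi_2)\cdot p'+(\xi_3-\xi_4)\cdot p'' ,$$
with $p',p''\in C_c^\infty$.

By Fourier inversion, $\operatorname{Im}T_p$ is a superposition, with Schwartz weights, of products $(\partial b)\,b'$. The factors $b,b'$ are as in Lemma 9, formed from $v$. Since $\|\partial\kappa\|_{L^\infty L^2}\lesssim\epsilon$, (16) gives
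$$\Big|\int\chi\kappa\,(\partial b)\,b'\,dx\Big|\lesssim\|b\|_{\dot H^{1/2}}\|b'\|_{\dot H^{1/2}} .$$
By Lemma 9 and (B4), the total contribution is $\lesssim c_1^4$. ∎

## 6. Proof of Proposition 6

Put $\vartheta=C_0^{-1}+\epsilon^{1/2}$.

### Energy

We have $\frac d{dt}\|w\|_{L^2_x}^2=2\operatorname{Im}\int\bar wf$. Proposition 11 with $\chi=1$ and $Q=P_1$, together with Lemma 8, gives
$$\|P_1X\|_{L^\infty L^2}\lesssim\vartheta c_1 .$$
This improves (B1). It also gives $\|w\|_{L^\infty H^1}\lesssim\vartheta c_1$ for either choice of $Q$.

### The interaction identity

Let primes denote the corresponding objects at a scale $\mu\le1$. Thus $\mu|w'|+|\partial w'|\lesssim\phi'$ and $\|\Theta'\phi'^2\|_1\lesssim\epsilon^2\mu^{-n-1}c_\mu^2$.

On $\mathbb R^{2n}$ put $\Psi=w(x)w'(y)$, $\mathbf g=\gamma^{-1}(x)\oplus\gamma'^{-1}(y)$ and $\mathbf L=\partial_A\mathbf g^{AB}\partial_B$. Then
$$i\Psi_t+\mathbf L\Psi=\mathbf f:=f(x)w'(y)+w(x)f'(y).$$
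Let $a=\mu^{-1}\langle\mu(x-y-z)\rangle$, $\mathbf b=\mathbf g\,\partial a$ and $\mathbf M=\mathbf b\cdot\partial+\frac12\operatorname{div}\mathbf b$. Integration by parts gives
$$\begin{aligned}\frac d{dt}\operatorname{Im}\!\int\bar\Psi\,\mathbf b\cdot\partial\Psi={}&\int\big(2\mathbf g^{AB}\partial_A\mathbf b^C-\mathbf b\cdot\partial\mathbf g^{BC}\big)\operatorname{Re}(\partial_B\bar\Psi\,\partial_C\Psi)-\frac12\int(\mathbf L^2a)|\Psi|^2\\&+\operatorname{Im}\!\int\bar\Psi\,\mathbf b_t\cdot\partial\Psi+2\operatorname{Re}\!\int\mathbf M\Psi\,\bar{\mathbf f}.\end{aligned}$$

Integrate in time. Each of the following three contributions is $O(\vartheta^2\mu^{-n-2}c_\mu^2c_1^2)$.

1. *Boundary terms.* These are controlled by the energy bound.

2. *Terms with a derivative on $\gamma$ or $\gamma'$.* By (13) their integrands are bounded by $(\mu^{-2}\Theta(x)+\Theta'(y))\phi(x)^2\phi'(y)^2$. Apply (12) and (B1).

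3. *Source terms.* Split $\mathbf M=\mathbf M_x+\mathbf M_y$, and consider $f(x)w'(y)$. The part $\mathbf M_x$ gives the second expression of Proposition 11, integrated against $|w'(y)|^2$. Since $\mathbf M_y$ is skew-adjoint, it gives the first expression, integrated against $\gamma'^{-1}\operatorname{Im}(\bar w'\partial w')$. The test functions are first derivatives of $a$. Up to a constant they belong to $\mathcal X$, and also to its version at scale $\mu$. The term $w(x)f'(y)$ is treated symmetrically.

Write $a_{jk},a_{jklm}$ for $x$-derivatives of $a$. Put
$$Z^j=\big(\gamma^{jk}(x)\partial_{x_k}-\gamma'^{jk}(y)\partial_{y_k}\big)\Psi,\qquad G^{jk}=\gamma^{jk}(x)+\gamma'^{jk}(y).$$
We conclude, uniformly in $z$, that
$$\int_0^T\!\!\iint\Big(2a_{jk}\operatorname{Re}(Z^j\bar Z^k)-\tfrac12G^{jk}G^{lm}a_{jklm}|\Psi|^2\Big)\lesssim\vartheta^2\mu^{-n-2}c_\mu^2c_1^2.\tag{20}$$
The weight satisfies
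$$(a_{jk})\ge\mu\langle\mu(x-y-z)\rangle^{-3}I,\qquad|a_{jklm}|\le C_n\mu^3\langle\mu(x-y-z)\rangle^{-3}.$$
Here and below $C_n$ depends only on $n$.

### Separated frequencies

Take $Q=P_1$ and $\mu\le1/K$. Then (20) gives
$$[\partial w,\mu w']_\mu\le C_n\mu\big([w,\partial w']_\mu+[w,\mu w']_\mu\big)+C\vartheta\mu^{-(n+1)/2}c_\mu c_1 .$$
By Lemma 8, replacing $w,w'$ by $W,W'$ costs
$$[r,\phi']_\mu+[\phi,r']_\mu\lesssim\epsilon\mu^{-(n+1)/2}c_\mu c_1 .$$
For $\mu\le K^{-11}$ this follows from $r\lesssim\epsilon\phi$, $r'\lesssim\epsilon\phi'$ and (B2). For larger $\mu$, discard the weight, put $r$ or $r'$ in $L^2_{t,x}$, and put the other factor in $L^\infty L^2$.

The bracket is translation invariant in each argument. By Minkowski's inequality, each of the three brackets formed with $W,W'$ is comparable to $\beta=[P_1X,P_\mu X]_\mu$, with constants depending only on $n$. Thus
$$\beta\le C_nK^{-1}\beta+C\vartheta\mu^{-(n+1)/2}c_\mu c_1 .$$
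We fix $K\ge2C_n$. This improves (B2).

### Equal frequencies

Take $\mu=1$, $w'=w$ and $z=0$. Use wide $Q$ if $n=2$, and $Q=P_1$ otherwise. We claim that
$$\int_0^T\mathcal D(w)\,dt\lesssim\vartheta^2c_1^4.\tag{21}$$

The first term of (20) is at least $2\langle x-y\rangle^{-3}|Z|^2$, and
$$Z=\gamma^{-1}(x)(\partial_x-\partial_y)\Psi+O\big(|\gamma(x)-\gamma(y)|\phi(x)\phi(y)\big).$$
By (12) and (13), the error contributes $O(\epsilon^2c_1^4)$.

It remains to replace $G$ by $2I$. For $n\ge4$ the difference is $O(\epsilon^2)\langle x-y\rangle^{-3}|\Psi|^2$, which is absorbed by $\mathsf k$.

For $n=2,3$, the coefficient error is a sum of products $\kappa_1(x)\kappa_2(y)$. Both factors are bounded multipliers on $\dot H^{(3-n)/2}$, and one has norm $O(\epsilon)$, by (6) and (16). Since $|\widehat{\partial^4\langle\cdot\rangle}(\xi)|\lesssim|\xi|^{3-n}$, the error is
$$\lesssim\epsilon\,\||w|^2\|_{L^2\dot H^{(3-n)/2}}^2\lesssim\epsilon c_1^4 .$$
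For $n=3$ the last inequality is (B3). For $n=2$, (B4) controls bounded frequencies. At high frequencies use $|w|^2=|W|^2-|W^\top|^2$, where $|W|^2$ has bounded spectrum and $\partial|W^\top|^2=O(r\phi)$. This proves (21) and improves (B4).

If $n\ge3$, then $\mathsf k\gtrsim\langle x\rangle^{-7}$, so (21) gives $\|\omega_1*|w|\|_4\lesssim\vartheta^{1/2}c_1$. Moreover $|P_1X|\lesssim\omega_1*|w|+\epsilon\phi$.

If $n=2$, Lemma 9 and $\dot H^{1/2}\subset L^{4,2}$ give $\|\partial P_1w\|_{L^4L^{8,4}}\lesssim\vartheta^{1/2}c_1$. Moreover $|P_1X|\lesssim|\partial P_1w|+\epsilon\phi$ by (15).

In both cases (B3) improves. Choosing $C_0$ large and then $\epsilon$ small proves Proposition 6. ∎

## 7. Global existence

**Proof of Theorem 1(a).** Gauge the data by Lemma 5, and the local solution by Lemma 4.

Consider the supremum of the ratios of left to right sides in (B1)–(B4). It is continuous in $T$. Indeed $F-E\in C_tH^\infty$ and $c_\lambda\ge c_1\min(\lambda^{1/4},\lambda^{-s})$. So the ratios tend to zero, locally uniformly in $T$, as any frequency tends to $0$ or $\infty$.

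At $T=0$ the supremum is at most $C_0^{-1}$. By Proposition 6 it stays at most $1/2$. In particular $\|F\|_*\lesssim\epsilon\ll\epsilon_1$, so the gauge persists.

Since $c_\lambda\le C(F_0)\min(\lambda^{1/4},\lambda^{-s})$, we obtain
$$\sup_t\|A(t)\|_{L^\infty}\lesssim\sum_\lambda\lambda c_\lambda<\infty .$$
The local theory makes the solution global. The stated bounds follow from (B1) and (6). ∎

**Proof of Theorem 2.** It suffices to find a parametrization in $\mathcal E$ satisfying (2). We use the following theorem of Müller and Šverák [MS, §4]. A complete, simply connected, noncompact immersed surface with small $\|A\|_{L^2}$ has a conformal parametrization $F^c$ by $\mathbb R^2$ such that
$$|g^c-I|\lesssim\|A\|_{L^2}^2,\qquad\|\partial^2F^c\|_{L^2}\lesssim\|A\|_{L^2}.$$

The Beltrami coefficient $\beta$ of $g_0$ lies in $H^\infty$, and $\|\beta\|_{L^\infty}<1$. The principal solution of the Beltrami equation is a diffeomorphism with $\bar z$-derivative $(1-\beta\mathcal B)^{-1}\beta\in H^\infty$, where $\mathcal B$ is the Beurling transform. Its inverse $\Phi$ satisfies $\partial\Phi-I\in H^\infty$, and $F_0\circ\Phi$ is conformal. This map differs from $F^c$ by a similarity of $\mathbb R^2$, and its metric tends to $I$ at infinity. So it obeys the same two bounds.

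Let $b_R$ be the mean of $\Phi-\mathrm{id}$ on $R\le|x|\le2R$. Let $\chi$ be a cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. Put
$$\Phi_R=\mathrm{id}+b_R+\chi(\cdot/R)(\Phi-\mathrm{id}-b_R).$$
On $|x|\ge R$, both $\|\partial\Phi_R-I\|_{L^\infty}$ and $\|\partial^2\Phi_R\|_{L^2}$ tend to zero as $R\to\infty$. For large $R$, $\Phi_R$ is a proper local diffeomorphism, hence a diffeomorphism. The map $F_0\circ\Phi_R(\cdot-b_R)$ belongs to $\mathcal E$ and satisfies (2) with $\Lambda=2$. ∎

**Proof of Corollary 3.** By (3), Theorem 1 applies to $P_{\le\lambda}F_0$, with $2\Lambda$ in place of $\Lambda$. The initial reparametrizations are uniformly bi-Lipschitz. Translate the parameter so that they fix the origin.

The solutions have $g\approx I$, and $\partial X,F_t$ are bounded in $L^\infty L^n$. They are therefore uniformly Lipschitz in $x$ and uniformly $\frac12$-Hölder in $t$. Along a subsequence, $F$ converges locally uniformly, $X$ converges in $L^2_{\rm loc}$, and $\partial X,F_t$ converge weakly. We may thus pass to the limit in $N(X)F_t=J(X)g^{jk}(X)F_{jk}$. ∎

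## 8. Scattering and wave operators

For a graph $(x,u)$ with $u\in\mathbb C$, the vertical block of $J$ is multiplication by $i(\det g)^{-1/2}$. The vertical part of $JF_t=-H$ is therefore
$$iu_t+\partial_j\big(\sqrt{\det g}\,g^{jk}\partial_ku\big)=0 .$$
So $\|u\|_{L^2_x}$ is conserved, and
$$iu_t+\Delta u=\mathcal N:=\operatorname{div}\mathcal C(\partial u),$$
where $\mathcal C$ is smooth, odd and vanishes to third order. We use the Strichartz estimates of [KT].

Suppose the image of a gauged $F=(x+Y,v)$ is a graph of slope at most one. Then $\mathrm{id}+Y$ is uniformly bi-Lipschitz and $v=u\circ(\mathrm{id}+Y)$. The chain rule and the Gagliardo–Nirenberg inequality give
$$\|u\|_{\dot H^s}\lesssim\|F-E\|_{\dot H^s}.\tag{22}$$

**Proof of Theorem 1(b).** Each $P_\lambda X$ lies in $L^5_{t,x}$ and is uniformly Lipschitz in $(t,x)$. So it tends to zero uniformly as $t\to\infty$. Since $\sum c_\lambda<\infty$, we get $\|X-\partial E\|_{L^\infty_x}\to0$. Hence the submanifold is eventually a graph.

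By (22), $u$ is bounded in $H^s$. It tends to zero in $W^{4,\infty}$ by interpolation. Condition (4) gives
$$\|Y\|_{L^2_x}\lesssim\|X-\partial E\|_{L^\infty_x}\|(Y,v)\|_{L^2_x}.$$
So $Y$ is bounded in $L^2$, and $\|Y\|_{L^\infty_x}\to0$.

It suffices to show that $\mathcal N$ lies in a dual Strichartz space on some interval $[T,\infty)$. This gives scattering in $L^2$, and the $H^s$ bound then gives scattering in $H^{s-1}$.

*The case $n\ge3$.* Put $q=2n/(n-2)$. By interpolation,
$$\|\mathcal N\|_{L^2L^{q'}}\lesssim\|u\|_{L^6W^{2,3q'}}^3\lesssim\|u\|_{L^2L^q}\|u\|_{L^\infty W^{3,n}}^2 .\tag{23}$$
The last factor tends to zero as $T\to\infty$. The endpoint Strichartz estimate then bounds $\|u\|_{L^2L^q}$ on $[T,\infty)$, and hence bounds $\mathcal N$.

*The case $n=2$.* Rescale dyadically so that $\|u\|_{L^2_x}\le\epsilon$. Since $\|\partial^2u\|_{L^2_x}\lesssim\|A\|_{L^2}$, we have $\|u\|_{H^2}\lesssim\epsilon$. On $[T,T']$ make the bootstrap assumption
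$$\mathsf b:=\sup_\lambda\langle\lambda\rangle^2\|P_\lambda u\|_{L^3L^6}\le1 .$$
Interpolation with the $H^2$ and $H^s$ bounds gives
$$\|P_\lambda u\|_4\lesssim\min\big\{\epsilon^{1/4}\langle\lambda\rangle^{-2},\ C(F_0)\langle\lambda\rangle^{-5}\big\}.\tag{24}$$
Below, $o(1)$ refers to $T\to\infty$, uniformly in $T'$.

The terms of order at least five in $\mathcal N$ are $o(1)$ in $L^{4/3}W^{2,4/3}$, because $u\to0$ in $W^{4,\infty}$. Decompose the cubic term dyadically. By (24), the resulting series is dominated in that space by a fixed summable sequence.

Each fixed term containing two indices $\mu\le\lambda/K$ is $o(1)$. Indeed,
$$\|u-v\|_4\lesssim\|Y\|_\infty\|\partial u\|_4=o(1),$$
and $\|\partial P_\mu v\,\partial P_\lambda v\|_{L^2([T,\infty)\times\mathbb R^2)}=o(1)$ by (11). The third factor goes in $L^4$. By dominated convergence, the sum of all these terms is $o(1)$.

In the remaining part $\mathcal N_0$ the three indices are comparable, so
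$$\langle\lambda\rangle^2\|P_\lambda\mathcal N_0\|_{4/3}\lesssim\epsilon^{3/4}\lambda\langle\lambda\rangle^2\sum_{\mu\gtrsim\lambda}\mu^3\langle\mu\rangle^{-6}\lesssim\epsilon^{3/4}.$$
The Strichartz estimates give $\mathsf b\lesssim\epsilon^{3/4}+o(1)$. This closes the bootstrap for large $T$. Finally, (24) yields $\mathcal N\in L^{4/3}([T,\infty)\times\mathbb R^2)$. ∎

**Proof of Theorem 1(c).** Let $U=e^{it\Delta}u_+$. Its slope tends to zero. So for large $\ell$, part (a) gives a gauged global solution $F^\ell$ whose image at time $\ell$ is the graph of $U(\ell)$.

The bounds in Lemmas 4 and 5 depend only on the metric bounds and Sobolev norms of the data. Hence $F^\ell-E$ is bounded in $L^\infty\dot H^s$, uniformly in $\ell$. By (22), the graph functions $u^\ell$ are uniformly bounded in $H^s$ as long as their slopes are at most one.

Let $\mathcal S=L^2L^q$ if $n\ge3$, and $\mathcal S=L^3L^6$ if $n=2$. Given a small $\delta>0$, choose $T$ such that $\|U\|_{\mathcal S\cap L^\infty_{t,x}}\le\delta$ on $[T,\infty)$. Working backwards from $\ell$ within $[T,\ell]$, assume
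$$\|u^\ell-U\|_{\mathcal S\cap L^\infty L^2}\le\delta .$$
By interpolation the slope stays small.

The dual Strichartz norm of $\mathcal N$ is at most $C(u_+)\delta^{1+\theta}$ for some $\theta>0$. For $n\ge3$ this follows from (23). For $n=2$ it follows from
$$\|\mathcal N\|_{4/3}\lesssim\|u^\ell\|_{L^4W^{2,4}}^3\lesssim\|u^\ell\|_{L^3L^6}^{9/4}\|u^\ell\|_{L^\infty H^8}^{3/4}.$$
So the assumption improves, and it holds on all of $[T,\ell]$.

Translate the parameters so that $F^\ell(t_0,0)$ is bounded for one fixed large $t_0$. Let $\ell\to\infty$ as in Corollary 3. The limit is a global strong solution with the stated regularity, and it is a graph for large $t$. Since $\delta$ was arbitrary, $u(t)-U(t)\to0$ in $L^2$, and hence in $H^{s-1}$. ∎
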